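\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
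\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Bim}{\mathrm{Bim}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}

\title[Subfactors with property (T)]{Subfactors with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every standard invariant is realised by an inclusion of II$_1$ factors with property (T). In particular, every value of the Jones index occurs for an irreducible inclusion of such factors. More generally, every finitely generated rigid C$^*$-tensor category is a full subcategory of the bimodules of a property (T) factor. The factors are generated by projective representations of Kazhdan groups whose lifting obstruction is operator valued and can be prescribed.
\end{abstract}
\maketitle

\section*{Introduction}
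Jones proved that the index of an inclusion of II$_1$ factors lies in the set
\[
\mathcal{J}=\{4\cos^2(\pi/n):n\geq 3\}\cup[4,\infty]
\]
\cite{JO83}. The index is refined by the standard invariant, which records the tensor category of bimodules generated by the inclusion. Popa showed that all finite values in $\mathcal J$ occur for irreducible inclusions and that every standard lattice comes from a subfactor \cite{PO93,PO95}. The factors may be taken isomorphic to $L(\bF_\infty)$ \cite{PS03,BHP12}.

Factors with property (T), introduced by Connes and Jones \cite{CJ85}, have far fewer symmetries. Their outer automorphism groups and fundamental groups are countable \cite{CO80,CJ85}, and so is the set of indices of their subfactors \cite{PO86}. De la Harpe asked which indices occur in the factors of Kazhdan groups \cite[Problem 5]{DLH95}; see \cite{AACK25} for recent work. We study this problem for the class of all property (T) factors.

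\begin{question}\label{q:main}
Which standard invariants arise from inclusions of II$_1$ factors with property (T)? Which indices occur for irreducible inclusions?
\end{question}

Subgroups and finite group actions give many inclusions of integer index. Very recently, property (T) factors with non-trivial fundamental group were found in \cite{EX26}. An element $t$ of the fundamental group yields a subfactor of index $2+t+t^{-1}$, but this subfactor is reducible. Falgui\`eres and Raum used property (T) subalgebras to realise every fusion category as the bimodule category of a II$_1$ factor \cite{FR13}, but their factors are amalgamated free products and do not have property (T). To our knowledge, no irreducible inclusion of property (T) factors with non-integer index was known. We answer Question \ref{q:main} in full.

\begin{theorem*}[{cf. Theorem \ref{thm:subfactor} and Corollary \ref{cor:index}}]
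The standard invariant of any finite index inclusion of separable II$_1$ factors is the standard invariant of an inclusion of II$_1$ factors with property (T). Every finite value in $\mathcal J$ is the index of an irreducible inclusion of II$_1$ factors with property (T).
\end{theorem*}

This covers, for instance, the subfactor of index $4\cos^2(\pi/5)$, the Haagerup subfactor, and the Temperley--Lieb--Jones invariants of all indices above $4$. We deduce it from a statement about tensor categories.

\begin{theorem*}[{cf. Theorem \ref{thm:category} and Corollary \ref{cor:abstract}}]
Every finitely generated rigid C$^*$-tensor category with simple unit is equivalent to a full subcategory of the bimodules of a II$_1$ factor with property (T).
\end{theorem*}

Our construction bears some resemblance to the last section of Gir\'on Pacheco's paper \cite{GP25}. There a projective representation of a Kazhdan group $\Gamma$ is viewed as a genuine representation of a central extension $H$, and property (T) of $H$ is used to exclude certain lifting obstructions on the hyperfinite II$_1$ factor. Our extensions are used for existence, and they need not be central. If $\Gamma=H/\langle\!\langle r_1,\dots,r_n\rangle\!\rangle$, a representation $u$ of $H$ with scalar values $u(r_k)$ is a projective representation of $\Gamma$, and these scalars determine its lifting obstruction. We prescribe unitaries as the values $u(r_k)$ instead. As long as $H$ is Kazhdan, they end up in an algebra with property (T).

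Chifan, Drimbe and Ioana embedded every separable II$_1$ factor into a property (T) factor by prescribing the values of relators \cite{CDI23}, using the wreath-like products of \cite{CIOS23}. In their construction the values come from an algebra that is fixed in advance. This is not enough here, since a bimodule has to extend to the new generators $u(h)$ as well. The new point is that the prescribed value of $u(r_k)$ may \emph{depend on $u$ itself} (Theorem \ref{thm:relators}). We solve the resulting equations by eliminating free Haar unitaries along collapses of a CAT(0) complex. This can be seen as a counterpart in free probability of the Cohen--Lyndon theorem \cite{CL63}. The triangles of groups that we start from are of the type studied in \cite{EJ10,CK23}. Transferring a tensor category to a relative commutant is an idea familiar from \cite{LR95,PO95}.

Our factors are not presented as group factors, so de la Harpe's question in its original form is not decided here.

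\section{Preliminaries}
All von Neumann algebras have separable predual and a fixed faithful normal tracial state $\tau$, which inclusions preserve. We write $E_A$ for the trace preserving expectation onto $A$, $\Tr$ for the non-normalised trace on matrices, and $\cR$ for the hyperfinite II$_1$ factor.

A II$_1$ factor $M$ has property (T) if there are a finite set $F\subset M$ and $\varepsilon>0$ such that every $M$-bimodule with a unit vector $\xi$ satisfying $\|x\xi-\xi x\|<\varepsilon$ for $x\in F$ has a non-zero central vector. This property passes to finite index subfactors and extensions \cite{PO86}. A II$_1$ factor generated by a representation $u$ of a Kazhdan group has property (T), as one sees from the representations $\xi\mapsto u_h\xi u_h^*$ (cf. \cite{CJ85}).

We will use two standard facts about amalgamated free products.

\begin{lemma}\label{lem:nielsen}
Let $A\subset D$, let $U$ be the generator of $L(\bZ)$ and let $a,b\in\cU(A'\cap D)$. Then $U\mapsto aU^{\pm1}b$ defines a trace preserving automorphism of $D*_A(A\ovt L(\bZ))$ that fixes $D$.
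\end{lemma}
\begin{proof}
Consider the words $x_0U^{\varepsilon_1}x_1\cdots U^{\varepsilon_m}x_m$ with $m\geq1$, $x_i\in D$, $\varepsilon_i=\pm1$ and $E_A(x_i)=0$ whenever $\varepsilon_i\neq\varepsilon_{i+1}$. They have trace zero and, together with $D$, span a dense $^*$-subalgebra. The substitution maps such words to such words, because $E_A(wxw^*)=E_A(x)$ for $w\in\cU(A'\cap D)$. Its inverse has the same form.
\end{proof}

\begin{lemma}\label{lem:coarse}
Let $Q_1,Q_2$ be II$_1$ factors and $N=D*_A(A\ovt(Q_1*Q_2))$. Then $Q_1'\cap N=A$. If $\theta:Q_1\to Q_2$ is an isomorphism and $x\in N$ satisfies $yx=x\theta(y)$ for all $y\in Q_1$, then $x=0$.
\end{lemma}
\begin{proof}
Decompose $L^2(N)$ according to reduced words. Then $L^2(N)\ominus L^2(A\ovt Q_1)$ is a multiple of the coarse $Q_1$-bimodule, and $L^2(N)$ is a multiple of the coarse $Q_1$-$Q_2$-bimodule. Coarse bimodules over diffuse algebras have no non-zero intertwining vectors.
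\end{proof}

\subsection{Bimodules}\label{subsec:bim}
Let $A$ be a II$_1$ factor and $\Bim(A)$ the C$^*$-tensor category of $A$-bimodules with finite left and right dimensions. Each object is isomorphic to $\cH(\varphi)=\varphi(1)(\bC^n\otimes L^2(A))$ for a normal $^*$-homomorphism $\varphi:A\to M_n(A)$ defining the left action. Its right dimension is $\Tr(\varphi(1))$. The morphisms $\varphi\to\varphi'$ are the matrices $T=\varphi'(1)T\varphi(1)$ over $A$ with $T\varphi(a)=\varphi'(a)T$ for $a\in A$. The tensor product $\cH(\varphi)\otimes_A\cH(\varphi')$ corresponds to $\varphi\odot\varphi'=(\id\otimes\varphi')\circ\varphi$.

A full subcategory $\cC\subset\Bim(A)$ is \emph{finitely generated} if it consists of the subobjects of finite sums of tensor powers of one self-conjugate object. When an operator multiplies a matrix, it does so entrywise.

\begin{definition}
Let $A\subset B$. A \emph{frame} for $\varphi:A\to M_n(A)$ is a matrix $V\in M_{n,k}(B)$ such that $VV^*=\varphi(1)$ and $\varphi(a)V=Va$ for all $a\in A$.
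\end{definition}

If $V$ and $V'$ are frames for $\varphi$ and $\varphi'$, then $V\oplus V'$ is a frame for $\varphi\oplus\varphi'$ and
\begin{equation}\label{eqn:frameproduct}
V\odot V'=(1_n\otimes V')(V\otimes 1_{k'})
\end{equation}
is a frame for $\varphi\odot\varphi'$. If a projection $e$ is an endomorphism of $\varphi$, then $eV$ is a frame for the corresponding subobject.

\begin{lemma}\label{lem:frame}
For every $\varphi:A\to M_n(A)$ there is an inclusion $A\subset B$ such that $\varphi$ has a frame over $B$ and $A'\cap B$ is diffuse and finitely generated.
\end{lemma}
\begin{proof}
Enlarging $n$, we may assume that $p=\varphi(1)\neq1$. Choose a projection $q\in M_n(\cR)$ with $\Tr(q)=\Tr(p)$. The two embeddings of $A\oplus\bC$ into $M_n(A\ovt\cR)$ given by
\[
(a,z)\mapsto \varphi(a)+z(1-p),\qquad (a,z)\mapsto a\otimes q+z(1-q)
\]
induce the same trace. The tracial HNN extension \cite{UE05,FV12} therefore contains a unitary $t$ conjugating the second to the first. This extension has the form $M_n(B_0)$ with $A\ovt\cR\subset B_0$, and $V=tq$ is a frame.

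Set $B=B_0\ovt\cR$, so that $A'\cap B=(A'\cap B_0)\ovt\cR$. Let $(a_i)$ be a sequence of contractions generating $A'\cap B_0$ and $(e_i)$ a sequence of non-zero orthogonal projections in $\cR$. Then $A'\cap B$ is generated by $\sum_i a_i\otimes e_i$ and the finitely generated algebra $1\otimes\cR$.
\end{proof}

\section{Projective representations with operator valued obstruction}
In this section we construct representations of a Kazhdan group in which given relators take prescribed values. We first describe the group and the complex on which its quotient acts.

\subsection{A Kazhdan group}
Fix $n\geq1$ and a prime $\ell\geq\max(11,6n+1)$. Let $\Pol$ be the additive group of polynomials of degree at most $2$ in $t$ over the field with $\ell$ elements. Put $K=\Pol\rtimes S$, where $S\cong\bZ/\ell$ acts by the translations $t\mapsto t+c$. The group $K$ is generated by $S$ and $X=\langle t^2\rangle$.

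Take a triangle with vertices $v_1,v_2,v_3$ and trivial face group. To the edge opposite $v_i$ attach a group $X_i\cong\bZ/\ell$. To $v_i$ attach a copy $H_i$ of $K$, identifying the two adjacent edge groups with $S$ and $X$. We require that $X_1$ corresponds to $S$ in both $H_2$ and $H_3$. Let $H$ be the colimit of this triangle of groups. It is generated by $H_2$ and $H_3$.

\begin{lemma}\label{lem:T}
The group $H$ has property (T).
\end{lemma}
\begin{proof}
For a subgroup $L\subset K$ write $P_L$ for the projection onto the $L$-fixed vectors. By \cite[Theorem 1.2]{EJ10}, a group generated by three finite subgroups has property (T) if, for each pair of them, the product of the two projections has norm at most some $\varepsilon<1/2$ in all representations without invariant vectors of the group they generate.

Consider such a representation of $K$ and let $X^c=\langle(t+c)^2\rangle$. Then
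\[
P_SP_XP_S=P_S\Big(\frac1\ell\sum_cP_{X^c}\Big)P_S .
\]
On the $\Pol$-fixed vectors $P_S$ vanishes. A non-trivial character of $\Pol$ is given by a non-zero linear functional $\chi$. The polynomial $c\mapsto\chi((t+c)^2)$ is non-zero and has degree at most $2$, so the average above is at most $2/\ell$ on the corresponding isotypic component. Hence $\|P_XP_S\|\leq\sqrt{2/\ell}<1/2$.
\end{proof}

For $1\leq j\leq 6n$ let $f_j=t^2+j\in K$. Denote its copies in $H_3$ and $H_2$ by $g_j$ and $h_j$. Set
\[
r_k=\prod_{j=6k-5}^{6k}g_jh_j\quad(1\leq k\leq n),\qquad \Gamma=H/\langle\!\langle r_1,\dots,r_n\rangle\!\rangle .
\]
Realise the triangle as a Euclidean equilateral triangle of side $1$, and let $e$ be the oriented edge from $v_2$ to $v_3$. For each $k$ attach a regular Euclidean $12$-gon of side $1$ with trivial group, whose boundary runs back and forth along $e$ and represents $r_k$. The resulting complex of groups has fundamental group $\Gamma$.

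\begin{lemma}\label{lem:cat0}
This complex of groups is developable, and its development $\cY$ is a locally finite CAT(0) complex.
\end{lemma}
\begin{proof}
By \cite[II.5.6 and III.$\cC$.4.17]{BH99} it suffices to check that the vertex links in the local developments have no cycle of length less than $2\pi$.

The link at $v_1$ is the bipartite coset graph of $(K;S,X)$, with edges of length $\pi/3$. Identify $K/S$ with $\Pol$. The common neighbours of two distinct vertices $f,f'\in\Pol$ correspond to the expressions $f'-f=a(t+c)^2$. There is at most one such expression, so cycles have at least six edges.

At $v_2$ and $v_3$ the link has, in addition, an edge of length $5\pi/6$ from $gS$ to $gf_jS$ for every $g\in K$ and $1\leq j\leq 6n$. The endpoints of such a long edge differ by $(t+c)^2+j$, where $j$ is non-zero modulo $\ell$. They are thus at distance at least $4\pi/3$ in the coset graph. Moreover, the unordered pair of endpoints determines $g$ and $j$, so no two long edges have the same endpoints. A cycle with one, two, or at least three long edges therefore has length at least $5\pi/6+4\pi/3$, $5\pi/3+\pi/3$, or $5\pi/2$ respectively.
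\end{proof}

We regard the original triangle as a cell of $\cY$. The group $\Gamma$ preserves the types of vertices and acts freely on the set of $2$-cells. The stabiliser of $v_i$ is $H_i$. Each $2$-cell is convex, so its boundary passes through each of its edges once. There is a $12$-gon $c_k$ with boundary path
\begin{equation}\label{eqn:boundary}
e,\quad \overline{g_{j}e},\quad g_jh_je,\quad \overline{g_jh_jg_{j+1}e},\quad\dots\qquad(j=6k-5),
\end{equation}
where the bar reverses orientation. We call $\gamma e$ the \emph{marked edge} of $\gamma c_k$. Triangles have no marked edge.

\begin{definition}
Let $Z$ be a finite set of $2$-cells of $\cY$. A \emph{free pair} of $Z$ consists of a cell $c\in Z$ and an edge $f$ of $c$ that is not the marked edge of $c$ and lies in no other cell of $Z$.
\end{definition}

\begin{lemma}\label{lem:collapse}
Let $Z$ be a non-empty finite set of $2$-cells, let $o\in\cY$ and let $y$ be a point of $\bigcup Z$ at maximal distance from $o$. Then $Z$ has a free pair $(c,f)$ with $y\in f$.
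\end{lemma}
\begin{proof}
The function $d(o,\cdot)^2$ is strictly convex, so $y$ is a vertex. If $x\neq y$ lies in a cell of $Z$ containing $y$, then $d(o,x)\leq d(o,y)$, and comparison gives $\angle_y(o,x)<\pi/2$. Hence the corners at $y$ of the cells of $Z$ form a subgraph of the link that lies in an open ball of radius $\pi/2$. This ball is a tree. So any component $\Lambda$ of the subgraph is a tree of diameter less than $\pi$. Each leaf of $\Lambda$ corresponds to an edge at $y$ lying in exactly one cell of $Z$.

If $\Lambda$ is a single corner of a cell $c$, then at least one of its two leaves is not the marked edge of $c$. Otherwise $\Lambda$ has leaves in two different corners. These corners cannot both have length $5\pi/6$, so one of them belongs to a triangle.
\end{proof}

\subsection{Solving the relations}
Let $A\subset B$ be an inclusion. Denote by $B\star_AB$ the algebraic amalgamated free product, and by $\iota_2,\iota_3$ the two canonical maps from $B$ into it. Fix self-adjoint elements $x_1,\dots,x_n\in B\star_AB$ that commute with $A$.

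Let $\cB$ be the free product over $A$ of copies $B_v$ of $B$, indexed by the vertices of $\cY$. Let $\fA$ be the universal unital C$^*$-algebra generated by $\cB$ and unitaries $U_f$ that commute with $A$, one for each oriented edge $f$, with $U_{\bar f}=U_f^*$. The group $\Gamma$ acts on $\fA$ by permuting indices, and we denote this action by $\sigma$. Taking the $U_f$ to be free Haar unitaries gives a $^*$-homomorphism from $\fA$ to
\[
\cM_0=\cB*_A(A\ovt L(\bF_\infty)),
\]
and so a $\Gamma$-invariant tracial state $\tau_\emptyset$ on $\fA$.

Define $j:B\star_AB\to\fA$ by sending the first copy of $B$ to $B_{v_2}$ and the second to $U_eB_{v_3}U_e^*$. After rescaling, we assume that $\|j(x_k)\|\leq1$. For a $2$-cell $c$, let $\hol(c)$ be the product of the $U_f$ along its boundary, starting with the marked edge if there is one. We wish to impose the relations
\begin{equation}\label{eqn:relation}
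\hol(c)=W_c,\qquad W_c=\begin{cases}1&\text{if $c$ is a triangle},\\ \sigma_\gamma(\exp(ij(x_k)))&\text{if } c=\gamma c_k.\end{cases}
\end{equation}
The unitary $W_c$ commutes with $A$ and involves only $\cB$ and the marked edge of $c$. So if $f$ is an edge of $c$ other than the marked one, \eqref{eqn:relation} can be solved uniquely for $U_f$. Let $\rho_{c,f}$ be the endomorphism of $\fA$ that replaces $U_f$ by this solution and fixes $\cB$ and the unitaries of all other edges.

\begin{lemma}\label{lem:confluence}
There is a unique family of tracial states $\tau_Z$ on $\fA$, indexed by the finite sets $Z$ of $2$-cells and starting from $\tau_\emptyset$, such that
\begin{equation}\label{eqn:recursion}
\tau_Z=\tau_{Z\setminus\{c\}}\circ\rho_{c,f}
\end{equation}
for every free pair $(c,f)$ of $Z$.
\end{lemma}
\begin{proof}
We argue by induction on $|Z|$. Free pairs exist by Lemma \ref{lem:collapse}. It remains to show that two free pairs $(c,f)$ and $(c',f')$ give the same right hand side.

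Suppose that $c\neq c'$. Then $f$ is not an edge of $c'$ and $f'$ is not an edge of $c$, so $\rho_{c,f}$ and $\rho_{c',f'}$ commute. By induction both right hand sides equal $\tau_{Z\setminus\{c,c'\}}\circ\rho_{c,f}\circ\rho_{c',f'}$.

Suppose that $c=c'$ and $f\neq f'$. The relation for $c$ can be written as $U_f=aU_{f'}^{\varepsilon}b$, where $\varepsilon=\pm1$ and $a,b$ are unitaries that commute with $A$ and involve neither $f$ nor $f'$. Let $\nu_{a,b}$ be the automorphism of $\fA$ given by
\[
U_f\mapsto U_{f'},\qquad U_{f'}\mapsto(a^*U_fb^*)^{\varepsilon}
\]
and fixing the other generators. Evaluating on generators gives $\nu_{a,b}\circ\rho_{c,f}=\rho_{c,f'}$. By induction $\tau_{Z\setminus\{c\}}=\tau_\emptyset\circ\rho$, where $\rho$ is a composition of substitutions attached to cells of $Z\setminus\{c\}$. None of these cells contains $f$ or $f'$, so $\rho\circ\nu_{a,b}=\nu_{\rho(a),\rho(b)}\circ\rho$. Now $\nu_{\rho(a),\rho(b)}$ is the exchange of two free generators followed by a substitution as in Lemma \ref{lem:nielsen}, and so it preserves $\tau_\emptyset$. Thus $\nu_{a,b}$ preserves $\tau_{Z\setminus\{c\}}$, as required.
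\end{proof}

For a finite set $F$ of edges, let $\fA_F$ be the C$^*$-subalgebra generated by $\cB$ and the $U_f$ with $f\in F$.

\begin{proposition}\label{prop:trace}
There is a $\Gamma$-invariant tracial state $\tau$ on $\fA$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item All relations \eqref{eqn:relation} hold in the GNS representation of $\tau$.
\item For every finite set $F$ of edges there is an endomorphism $\rho$ of $\fA$ fixing $\cB$ such that $\tau=\tau_\emptyset\circ\rho$ on $\fA_F$.
\end{enumerate}
\end{proposition}
\begin{proof}
Given $F$, choose a closed ball containing it, with centre $o$. Let $Z_0$ be the finite set of $2$-cells contained in this ball. If $Z\supsetneq Z_0$, Lemma \ref{lem:collapse} gives a free pair $(c,f)$ such that $f$ has an endpoint outside the ball. Then $c\notin Z_0$ and $f\notin F$, so $\tau_Z=\tau_{Z\setminus\{c\}}$ on $\fA_F$. By induction $\tau_Z=\tau_{Z_0}$ on $\fA_F$ for all $Z\supset Z_0$. Hence the net $(\tau_Z)$ converges to a tracial state $\tau$ satisfying (ii). Uniqueness in Lemma \ref{lem:confluence} gives $\tau_{\gamma Z}\circ\sigma_\gamma=\tau_Z$, so $\tau$ is invariant.

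For a free pair $(c,f)$ of $Z$, the map $\rho_{c,f}$ annihilates $\hol(c)-W_c$ and fixes $\hol(c')-W_{c'}$ for all other $c'\in Z$. By \eqref{eqn:recursion} and induction, $\tau_Z(|\hol(c)-W_c|^2)=0$ for all $c\in Z$. This proves (i).
\end{proof}

We can now prove the main result of this section. Note that the operators $j(x)$ below depend on the relative position of two copies of $B$, which is in turn constrained by $u$.

\begin{theorem}\label{thm:relators}
Let $A\subset B$ be tracial von Neumann algebras and let $\mathcal F\subset B\star_AB$ be a finite set of elements commuting with $A$. Then there are a Kazhdan group $H$ generated by finite subgroups $H_2$ and $H_3$, a tracial von Neumann algebra $\cN\supset B$, a $^*$-homomorphism $j:B\star_AB\to\cN$ with $j\circ\iota_2=\id_B$, and a representation $u:H\to\cU(\cN)$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u(H_i)$ commutes with $j(\iota_i(B))$ for $i=2,3$,
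\item $j(\mathcal F)\subset u(H)''$,
\item $u(H)'\cap\cN=A$.
\end{enumerate}
\end{theorem}
\begin{proof}
Replace $B$ by $B*_A(A\ovt Q)$ with $Q=L(\bF_2)$, and add to $\mathcal F$ the images under $\iota_2$ of the two generators of $Q$. Let $x_1,\dots,x_n$ be the real and imaginary parts of the elements of $\mathcal F$, and apply the constructions above. Let $\cM$ be the von Neumann algebra generated by $\fA$ in the GNS representation of $\tau$. It contains $\cB$ by Proposition \ref{prop:trace}(ii). Set $\cN=\cM\rtimes_\sigma\Gamma$, with canonical unitaries $\lambda_\gamma$, and identify $B$ with $B_{v_2}$.

Write $U_{ab}$ for the unitary of the edge from $v_a$ to $v_b$. Put $T_2=1$, $T_3=U_{23}$ and $T_1=U_{21}$. The relation for the base triangle gives $T_a^*T_b=U_{ab}$ for $a\neq b$. Define
\[
u_g=T_a\lambda_gT_a^*\qquad(g\in H_a).
\]
An element of the edge group of $[v_a,v_b]$ fixes $U_{ab}$, so the definitions at $v_a$ and $v_b$ agree on it. We obtain a representation $u$ of $H$, which commutes with $A$. As $H_i$ fixes $B_{v_i}$ pointwise, (i) holds.

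For $g\in H_3$ and $h\in H_2$ we have $u_gu_h=U_eU_{ge}^*\lambda_{gh}$. Multiplying six such terms and using \eqref{eqn:boundary} gives
\[
u_{r_k}=\hol(c_k)=\exp(ij(x_k)).
\]
Since $\|j(x_k)\|\leq1$, taking logarithms proves (ii).

For (iii), write $Q_w$ for the copy of $Q$ in $B_w$ and set $v=v_2$. Let $x=\sum_\gamma x_\gamma\lambda_\gamma\in\cN$ commute with $u(H)$. By (ii) it commutes with $Q_v$, so
\begin{equation}\label{eqn:intertwine}
yx_\gamma=x_\gamma\sigma_\gamma(y)\qquad(y\in Q_v,\ \gamma\in\Gamma).
\end{equation}
The same equation holds for the expectation of $x_\gamma$ onto $\fA_F''$. By Proposition \ref{prop:trace}(ii), $\fA_F''$ embeds into $\cM_0$ by a map fixing $\cB$. Apply Lemma \ref{lem:coarse} in $\cM_0$ and let $F$ increase. We find that $x_\gamma=0$ if $\gamma v\neq v$, and that $x_\gamma\in A$ if $\gamma v=v$.

Each $u_h$ commutes with $A$ and lies in $\cU(\cM)\lambda_{\bar h}$, where $\bar h$ is the image of $h$ in $\Gamma$. Hence the set $\{\gamma:x_\gamma\neq0\}$ is invariant under conjugation. Any $\gamma$ in it therefore fixes the whole orbit $\Gamma v$ pointwise. This orbit contains six vertices of $c_1$, so $\gamma$ fixes an interior point of $c_1$ and is trivial. Thus $x\in A$.
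\end{proof}

\begin{remark}
Composing $u$ with a set theoretic section $\Gamma\to H$ gives unitaries with $\tilde u_\gamma\tilde u_\delta=w_{\gamma,\delta}\tilde u_{\gamma\delta}$, where the $w_{\gamma,\delta}$ are products of conjugates of the $\exp(\pm ij(x_k))$. When the $x_k$ are scalars, $\tilde u$ is a projective representation of $\Gamma$ and $[w]\in H^2(\Gamma,\bT)$ is its lifting obstruction in the sense of \cite{GP25}.
\end{remark}

\section{Tensor categories acting on factors with property (T)}
We now apply Theorem \ref{thm:relators} to the matrix that compares two copies of a frame.

\begin{theorem}\label{thm:category}
Let $A$ be a II$_1$ factor and $\cC\subset\Bim(A)$ a finitely generated full subcategory. Then there are a II$_1$ factor $M$ with property (T) and a fully faithful unitary tensor functor $\cC\to\Bim(M)$ that preserves left and right dimensions.
\end{theorem}
\begin{proof}
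We construct a functor $\Phi$ with all the stated properties except that it reverses the order of tensor products. Applying the construction a second time, to the category generated by the image of $\Phi$, then proves the theorem.

Let $\varphi_0$ be a self-conjugate generator of $\cC$. Choose $A\subset B$ and a frame $V_0$ for $\varphi_0$ as in Lemma \ref{lem:frame}. Let $\mathcal F$ consist of the image under $\iota_2$ of a finite generating set of $A'\cap B$, together with the entries of $\iota_2(V_0)^*\iota_3(V_0)$. These entries commute with $A$ because $V_0$ is a frame. Apply Theorem \ref{thm:relators} and set $M=u(H)''$. Then
\begin{equation}\label{eqn:commutants}
A'\cap B\subset M,\qquad M'\cap\cN=A .
\end{equation}
In particular $M$ commutes with $A$, and its centre is contained in $A\cap A'=\bC$. So $M$ is a II$_1$ factor, and it has property (T) because $H$ does.

Call a frame $V$ over $B$ \emph{good} if for every $x\in M$ there is a matrix $y$ over $M$ with $xV=Vy$. The projection $VV^*$ has entries in $A$ and so commutes with $M$. The projection $V^*V$ has entries in $A'\cap B\subset M$. Hence $xV=Vy$ can be solved over $M$ exactly when
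\[
\psi_V(x)=V^*xV
\]
has entries in $M$, and the $x\in M$ with this property form a von Neumann subalgebra.

We claim that $V_0$ is good. Put $V_1=j(\iota_3(V_0))$ and $C=V_0^*V_1$. The matrix $C$ has entries in $M$. As $V_0V_0^*=V_1V_1^*$, we have $V_1=V_0C$ and $V_0=V_1C^*$. By Theorem \ref{thm:relators}(i),
\[
u_hV_0=V_0u_h\quad(h\in H_2),\qquad u_gV_0=V_1u_gC^*=V_0Cu_gC^*\quad(g\in H_3).
\]
Since $H_2$ and $H_3$ generate $H$, the claim follows. Goodness is clearly preserved by direct sums, by the products \eqref{eqn:frameproduct} and by passing to $eV$. So every object of $\cC$ has a good frame, and we may replace $\cC$ by the equivalent category of pairs $(\varphi,V)$ with $V$ good.

For such a pair, $\psi_V:M\to M_k(M)$ is a normal $^*$-homomorphism with $xV=V\psi_V(x)$. Set $\Phi(\varphi,V)=\cH(\psi_V)$. Its right dimension is $\Tr(V^*V)=\Tr(\varphi(1))$. For a morphism $T:(\varphi,V)\to(\varphi',V')$ set
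\[
\Phi(T)=V'^*TV.
\]
This matrix is defined over $B$ and commutes with $A$, so it has entries in $M$ by \eqref{eqn:commutants}. It intertwines $\psi_V$ and $\psi_{V'}$ because $T$ commutes with $M$. Thus $\Phi$ is a $^*$-functor. It is faithful since $T=V'\Phi(T)V^*$.

To see that $\Phi$ is full, let $Y:\psi_V\to\psi_{V'}$ be a morphism and put $T=V'YV^*$. For $x\in M$,
\[
xT=V'\psi_{V'}(x)YV^*=V'Y\psi_V(x)V^*=Tx .
\]
So $T$ has entries in $A$ by \eqref{eqn:commutants}. As $Y$ commutes with $A$, we have $T\varphi(a)=V'YaV^*=\varphi'(a)T$. Hence $T$ is a morphism, and $\Phi(T)=Y$.

Finally, \eqref{eqn:frameproduct} gives
\[
\psi_{V\odot V'}(x)=(V^*\otimes1)\big(1\otimes\psi_{V'}(x)\big)(V\otimes1).
\]
After flipping the two matrix legs, this is $(\psi_{V'}\odot\psi_V)(x)$. The same flip identifies $\Phi(T\odot1)$ with $1\odot\Phi(T)$ and $\Phi(1\odot T')$ with $\Phi(T')\odot1$. The flips are compatible with triple products, so $\Phi$ is a unitary tensor functor reversing the order. It maps solutions of the conjugate equations to solutions, and so preserves conjugates. The left dimension of a bimodule is the right dimension of its conjugate. Hence $\Phi$ takes values in $\Bim(M)$ and preserves both dimensions.
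\end{proof}

Every countably generated rigid C$^*$-tensor category with simple unit is equivalent to a full subcategory of $\Bim(L(\bF_\infty))$ \cite{BHP12}. This gives the following consequence.

\begin{corollary}\label{cor:abstract}
Every finitely generated rigid C$^*$-tensor category with simple unit, and in particular every unitary fusion category, is equivalent to a full subcategory of $\Bim(M)$ for some II$_1$ factor $M$ with property (T).
\end{corollary}

We can now answer Question \ref{q:main}.

\begin{theorem}\label{thm:subfactor}
Let $A\subset A_1$ be a finite index inclusion of II$_1$ factors. Then there is an inclusion $M\subset M_1$ of II$_1$ factors with property (T) that has the same index and the same standard invariant.
\end{theorem}
\begin{proof}
The $A$-bimodule $L^2(A_1)$ is a Q-system with respect to the multiplication and unit of $A_1$. Conversely, a Q-system in $\Bim(M)$ that is simple as a bimodule over itself is of the form $L^2(M_1)$ for a finite index extension $M\subset M_1$ of II$_1$ factors (see \cite{LO94,CHJP22}). The higher relative commutants of the inclusion, with their inclusions and Jones projections, are determined by the Q-system and the full subcategory it generates. Their traces and the index are determined by the left and right dimensions.

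Apply Theorem \ref{thm:category} to the category generated by $L^2(A_1)$, and let $M\subset M_1$ correspond to the image of this Q-system. The functor is fully faithful and preserves dimensions, so the two inclusions have the same index and standard invariant. The factor $M_1$ has property (T) because it is a finite index extension of $M$.
\end{proof}

Irreducibility can be read off from the standard invariant, and irreducible inclusions exist for all finite values in $\mathcal J$ by \cite{JO83,PO93}. We thus obtain the following.

\begin{corollary}\label{cor:index}
A real number is the index of an irreducible inclusion of II$_1$ factors with property (T) if and only if it lies in $\{4\cos^2(\pi/n):n\geq3\}\cup[4,\infty)$.
\end{corollary}

\begin{remark}
The factor in Corollary \ref{cor:index} has to depend on the index, since a single property (T) factor has only countably many indices \cite{PO86}. The group need not vary with the factor: $H$ depends only on the prime $\ell$, and one prime works for all finite sets $\mathcal F$ of bounded size.
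\end{remark}

\end{document}
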